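\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nota}{Notations}
\newtheorem*{oftp}{Organization of this paper}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
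\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\SB}{SB}

\title[Cancellation problem]{The birational cancellation problem for algebraic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when two stably birational tori, or torsors under tori, are birational. If they split over an abelian extension of prime exponent $p\leq 19$ or of exponent $4$, $8$ or $9$, we prove that equality of dimensions is the only condition. For larger prime exponents the same holds whenever certain ideal classes vanish, as they do for multinorm one tori. We deduce a unique factorization theorem for the function fields of these tori, and determine the least dimension of a variety in each stable birational class. We also classify up to birational equivalence the multinorm one tori whose Galois group is elementary abelian of odd order. Finally, we obtain cases of a conjecture of Koll\'ar on products of Severi--Brauer varieties.
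\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field. Two varieties over $k$ are \emph{stably birational} if they become birational after each is multiplied by an affine space. Clearly
\begin{center}
birational $\Rightarrow$ stably birational and of the same dimension.
\end{center}
The birational cancellation problem, which goes back to Zariski, asks when the converse is true. It is false for general varieties (\cite{BCSS}).

For algebraic tori, the right-hand side is a question on integral representations. By work of Voskresenskii and Endo--Miyata, two tori are stably birational exactly when their character groups have the same flabby class (see \cite{EM75}, \cite{CS77}, \cite{Vos98}). With this criterion, Hoshi--Yamasaki \cite{HY} sorted the tori of dimensions $3$ and $4$ into stable birational classes.

The left-hand side has no such description. Voskresenskii conjectured that cancellation holds in the trivial class, that is, for stably rational tori (\cite[p.~68]{Vos98}). This is true in dimension at most $3$ (\cite{Vos67}, \cite{Kun90}) and for most tori of dimension $4$ (\cite{Lem}). Outside the trivial class, the closest results that we know concern Severi--Brauer varieties, which are compactifications of torsors under tori. Amitsur \cite{Ami55} and Roquette \cite{Roq64} treated cyclic algebras and solvable crossed products, Koll\'ar \cite{Kol05} products of conics, and Hogadi \cite{Hog09} products of Severi--Brauer surfaces.

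A basic family of examples is given by the \emph{multinorm one tori}
\begin{equation*}
T_{\bK/k}:=\Ker(\N_{\bK/k}\colon \Res_{\bK/k}\G_m\rightarrow \G_m),
\end{equation*}
where $\bK=\prod_{i=1}^{r}K_i$ is a product of finite separable extensions of $k$. We call $\bK$ \emph{reduced} if no factor embeds into another one. Deleting a factor that contains another one does not change the stable birational class (\cite[Proposition 1.3]{End11}). Building on \cite{End01} and \cite{End11}, Hasegawa--Kanai--Oki \cite{HKO}, \cite{HKO2} decided the stable rationality of $T_{\bK/k}$ for several classes of Galois groups. The abelian case of their first theorem reads as follows.

\begin{thm}[{\cite[Theorem 1.2]{HKO}}]\label{thm:hko}
Let $p$ be an odd prime, and $\bK=\prod_{i=1}^{r}K_i$ a reduced product of intermediate fields of an abelian $p$-extension of $k$. Then $T_{\bK/k}$ is stably rational if and only if $r=1$ and $K_1/k$ is cyclic.
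\end{thm}

Theorem \ref{thm:hko} describes one stable birational class within one family. Our aim is to describe all birational classes, for arbitrary tori with a given splitting field.

\subsection{Main theorems}

Let $p$ be a prime, and $L/k$ a finite abelian $p$-extension with Galois group $G$ of exponent $e$. For a complex character $\chi$ of $G$, let $\cO_\chi$ be the ring generated by its values. For a $G$-lattice $M$, let $M_\chi$ be the quotient of $M\otimes_{\Z[G]}\cO_\chi$ by its torsion. We say that $M$, or the torus with character group $M$, is \emph{principal} if every $M_\chi$ is a free $\cO_\chi$-module.

Multinorm one tori and stably rational tori split by $L$ are principal (Lemma \ref{lem:prin}). If $e$ is a prime at most $19$ or $e\in\{4,8,9\}$, then the rings $\cO_\chi$ have class number one, and hence \emph{every} torus split by $L$ is principal.

\begin{thm}\label{mth1}
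Let $L/k$ be a finite abelian $p$-extension of exponent $e$, and let $Y$ and $Y'$ be torsors under principal $k$-tori split by $L$.
\begin{itemize}
\item[(1)] If $e$ is a prime or $e\in\{4,8,9\}$, then the following are equivalent:
\begin{enumerate}
\item $Y$ and $Y'$ are birational over $k$;
\item $Y$ and $Y'$ are stably birational over $k$, and $\dim Y=\dim Y'$.
\end{enumerate}
\item[(2)] For any $e$, condition \textup{(ii)} implies that $Y\times\A^{\varphi(e)}$ and $Y'\times\A^{\varphi(e)}$ are birational over $k$. Here $\varphi$ is Euler's function.
\end{itemize}
\end{thm}

For example, cancellation holds for all tori and all torsors under tori split by multiquadratic extensions, in any dimension and over any field. The two tori need not be isogenous. Note also that the bound in (2) depends neither on $[L:k]$ nor on $\dim Y$.

Our second theorem lists the birational classes of tori. Put $\Lambda:=\Zp[G]$.

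\begin{thm}\label{mth2}
Let $L/k$ be as in Theorem \ref{mth1} \textup{(1)}. To each indecomposable flabby $\Lambda$-lattice $F$ that is not permutation, one can attach a principal torus $T_F$ split by $L$ so that the following hold.
\begin{enumerate}
\item Every principal torus $T$ split by $L$ is birational over $k$ to a product
\begin{equation*}
\A^{m}\times T_{F_1}\times\cdots\times T_{F_n}.
\end{equation*}
The integer $m$ is unique, and $F_1,\ldots,F_n$ are unique up to order and isomorphism.
\item The least dimension of a $k$-variety stably birational to $T$ is $\dim T-m$.
\end{enumerate}
\end{thm}

Thus these birational classes form a free commutative monoid under products, and a common torus factor can always be cancelled. Moreover, $T$ is ruled over $k$ if and only if $m>0$. The number $m$ is computed by Lemma \ref{lem:addi}.

For multinorm one tori, the classification can be expressed by the fields themselves.

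\begin{thm}\label{mth3}
Let $p$ be an odd prime, and let $\bK$ and $\bK'$ be products of intermediate fields of an elementary abelian $p$-extension of $k$. Assume
\begin{itemize}
\item $\bK$ and $\bK'$ are reduced; and
\item $\bK\neq k$ and $\bK'\neq k$.
\end{itemize}
Then the following are equivalent:
\begin{enumerate}
\item $T_{\bK/k}$ and $T_{\bK'/k}$ are birational over $k$;
\item $T_{\bK/k}$ and $T_{\bK'/k}$ are stably birational over $k$;
\item up to the order of factors, $\bK'$ is obtained from $\bK$ by repeating the following move: in $\prod_j K_j$, replace a factor $K_i$ of degree $p$ by a cyclic extension $K_i'$ of degree $p$ such that $K_iK_j=K_i'K_j$ for all $j\neq i$.
\end{enumerate}
\end{thm}

In particular, if all factors of $\bK$ have degree greater than $p$, then the function field of $T_{\bK/k}$ determines $\bK$ among these algebras. At the other extreme, all products of $r$ distinct subfields of degree $p$ of one bicyclic field of degree $p^2$ give birational tori.

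\begin{rem}
The case of Theorem \ref{mth1} (1) in which $Y'$ is a split torus is Voskresenskii's conjecture for these splitting fields. Our method does not apply to non-abelian groups, or to groups whose order has two prime divisors. We do not decide here whether the conditions on $e$ and on principality are necessary.
\end{rem}

We outline the proof of Theorem \ref{mth1}. A stable birational equivalence yields a lattice with two surjections onto permutation lattices. The orbits of these permutation lattices form two linearly independent sets in a vector space over $\F_p$, and we connect the two sets by exchanging one orbit at a time. Each exchange gives a birational map, because it amounts to comparing two modules over a central simple algebra over a function field (Proposition \ref{prop:exch}). Before each exchange the lattice has to be modified at primes other than $p$, and Proposition \ref{prop:form} shows that this is harmless. Finally, we move from both sides toward a basis of maximal weight, so that no exchange raises the dimension. Theorem \ref{mth2} combines this argument with the computation of the essential dimension of tori in \cite{LMMR}.

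\subsection{Application to Severi--Brauer varieties}

Koll\'ar \cite[Conjecture 4]{Kol} conjectured that two products of Severi--Brauer varieties of the same dimension are birational as soon as their factors generate the same subgroup of the Brauer group. Theorem \ref{mth1} gives the following cases.

\begin{cor}\label{mth4}
Let $L/k$ be as in Theorem \ref{mth1} \textup{(1)}. Let $A_1,\ldots,A_r,B_1,\ldots,B_s$ be central simple $k$-algebras, each of which contains an \'etale subalgebra that is split by $L$ and has dimension equal to the degree of the algebra. Then the following are equivalent:
\begin{enumerate}
\item $\prod_i\SB(A_i)$ and $\prod_j\SB(B_j)$ are birational over $k$;
\item the two products have the same dimension, and the $A_i$ and the $B_j$ generate the same subgroup of $\mathrm{Br}(k)$.
\end{enumerate}
\end{cor}

Algebras of degree $2$ or $3$ are cyclic, so this contains the birational statements over fields in \cite{Kol05} and \cite{Hog09}.

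\begin{oftp}
Section \ref{sect:basic} collects the facts on torsors and lattices that we need. Section \ref{sect:modi} constructs the two kinds of birational maps on which the paper rests. Theorem \ref{mth1} and Corollary \ref{mth4} are proved in Section \ref{sect:pf1}. Section \ref{sect:pf2} contains the proof of Theorem \ref{mth2} and the example of norm one tori. Section \ref{sect:pf3} treats Theorem \ref{mth3}.
\end{oftp}

\begin{nota}
We keep $L/k$, $G$, $e$ and $\Lambda$ as above.
\begin{itemize}
\item The ring $\Lambda$ is local. Its maximal ideal $\fm$ consists of the elements whose augmentation $\varepsilon$ is divisible by $p$.
\item A \emph{$G$-lattice} (resp.~\emph{$\Lambda$-lattice}) is a $G$-module that is free of finite rank over $\Z$ (resp.~$\Zp$). It is \emph{permutation} if $G$ permutes a basis, and \emph{flabby} if $\widehat{H}^{-1}(H,-)$ vanishes on it for all subgroups $H$. The dual of $M$ is written $M^{\circ}$.
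\item Characters of $G$ are taken up to Galois conjugacy. Thus $\Z[1/p][G]=\prod_\chi\cO_\chi[1/p]$ and $M[1/p]=\bigoplus_\chi M_\chi[1/p]$.
\end{itemize}
\end{nota}

\section{Basic facts on torsors under tori}\label{sect:basic}

\begin{dfn}
A \emph{unit module} for $L/k$ is a $G$-module $U$ containing $L^\times$ such that $U/L^\times$ is a $G$-lattice.
\end{dfn}

Lifting a basis of $U/L^\times$ identifies $U$ with the unit group of a Laurent polynomial ring $L[U]$, on which $G$ acts semilinearly. Write $L(U)$ for its field of fractions, and put $Y_U:=\operatorname{Spec}L[U]^G$. This is a torsor under the torus with character group $M:=U/L^\times$. Conversely, a torsor $Y$ under that torus becomes trivial over $L$, and hence $Y=Y_U$ with $U=\Gamma(Y_L,\cO)^\times$. If $\xi\in\Ext^1_G(M,L^\times)$ is the class of $U$, we also write $Y(M,\xi)$ for $Y_U$. The torus itself is $Y(M,0)$.

We shall use this construction over larger fields as well. Let $L^\times\subset U_0\subset U$ be a submodule such that $A:=U/U_0$ is a lattice, and put $E:=L(U_0)$. Then $E^\times U$ is a unit module for $E/E^G$ with lattice $A$, and its field is $L(U)$. Consequently, the birational class of $Y_U$ depends only on $E$, $A$ and the class of $E^\times U$ in $\Ext^1_G(A,E^\times)$.

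The next lemma is a standard form of Hilbert's Theorem 90.

\begin{lem}[{\cite[\S1]{Len74}}]\label{lem:h90}
Let $E$ be a field on which $G$ acts faithfully.
\begin{enumerate}
\item We have $\Ext^1_G(P,E^\times)=0$ for every permutation $G$-lattice $P$.
\item If $G$ acts on $E(s_1,\ldots,s_n)$ by permuting the variables, then the fixed field is purely transcendental over $E^G$.
\end{enumerate}
In particular, if $U/U_0$ is permutation of rank $n$, then $Y_U$ is birational to $Y_{U_0}\times\A^n$.
\end{lem}

The following argument is due to Swan \cite{Swa69}.

\begin{lem}\label{lem:swan}
If $Y_U$ and $Y_{U'}$ are stably birational, then $U$ and $U'$ embed over $L^\times$ into a unit module $W$ so that $W/U$ and $W/U'$ are permutation.
\end{lem}

\begin{proof}
Take a variety $V$ that is open in both $Y_U\times\A^m$ and $Y_{U'}\times\A^{m'}$, and put $W:=\Gamma(V_L,\cO)^\times$. The ring $L[U][s_1,\ldots,s_m]$ is factorial with unit group $U$. Hence $W/U$ is the free abelian group on the prime divisors outside $V_L$, and these are permuted by $G$. The same applies to $U'$.
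\end{proof}

\begin{lem}\label{lem:prin}
Permutation $G$-lattices are principal. If two terms in a short exact sequence of $G$-lattices are principal, then so is the third. In particular, multinorm one tori and stably rational tori split by $L$ are principal.
\end{lem}

\begin{proof}
Each $\Z[G/H]_\chi$ is cyclic and torsion-free, hence free. The unique prime of $\cO_\chi$ above $p$ is principal, so $M_\chi$ is free if and only if the Steinitz class of $M_\chi[1/p]$ is trivial. This class is additive in exact sequences. The last assertion follows from the definition of $T_{\bK/k}$ and Lemma \ref{lem:swan}.
\end{proof}

Let $\cM$ be a $\Lambda$-lattice. A \emph{form} of $\cM$ is a $G$-lattice $M\subset\cM$ with $M\otimes\Zp=\cM$. The map $M\mapsto M[1/p]$ is a bijection from the forms of $\cM$ to the full $G$-stable $\Z[1/p]$-lattices in $\cM\otimes\Q$; its inverse is intersection with $\cM$. In particular, $\cM$ has a principal form.

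The group $\Ext^1_G(M,L^\times)=H^1(G,\Hom(M,L^\times))$ is killed by $\#G$. Hence restriction identifies these groups for all forms $M$ of $\cM$, and the resulting group is contravariant for homomorphisms of $\Lambda$-lattices.

\begin{dfn}
A \emph{local pair} $(\cM,\xi)$ consists of a $\Lambda$-lattice $\cM$ and an element $\xi$ of the group just described. Two local pairs $(\cM,\xi)$ and $(\cM',\xi')$ are \emph{linked} if both are obtained by restriction from a local pair $(\cN,\widetilde{\xi})$, along injections $\cM\rightarrow\cN$ and $\cM'\rightarrow\cN$ with permutation cokernels.
\end{dfn}

Finally, we recall flabby resolutions from \cite[\S1]{CS77}. Every $\Lambda$-lattice fits into an exact sequence
\begin{equation}\label{eq:flab}
0\rightarrow\cM\rightarrow P\rightarrow F\rightarrow 0
\end{equation}
with $P$ permutation and $F$ flabby, and $F$ is unique up to permutation summands. The Krull--Schmidt theorem holds for $\Lambda$-lattices, because simple $\Q[G]$-modules remain simple over $\Q_p$ (\cite[(30.18)]{CR81}). The lattices $\Zp[G/H]$ are indecomposable, as $\Lambda$ is local. For a torus $T$ split by $L$, apply \eqref{eq:flab} to $\cM=X^*(T)\otimes\Zp$, and let $F(T)$ be the sum of the indecomposable summands of $F$ that are not permutation. Then $F(T)$ is a stable birational invariant, and $F(T\times T')\cong F(T)\oplus F(T')$.

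\section{Two birational modifications}\label{sect:modi}

Put $c:=0$ if $e$ is a prime or $e\in\{4,8,9\}$, and $c:=\varphi(e)$ otherwise. We write $Y\approx Y'$ if $Y\times\A^c$ and $Y'\times\A^c$ are birational over $k$. This is an equivalence relation compatible with products.

\subsection{Change of forms}

The use of cyclotomic units below is modelled on the treatment of cyclic algebras in \cite{Ami55} and \cite{Roq64}.

\begin{lem}\label{lem:cycl}
Let $\chi$ be a non-trivial character of $G$. Put $\cO:=\cO_\chi$ and $\varpi:=1-\zeta_p\in\cO$, where $\zeta_p$ is a primitive $p$-th root of unity.
\begin{enumerate}
\item If $G$ acts faithfully on a field $E$, then the endomorphism $\varpi$ of $\cO$ induces zero on $\Ext^1_G(\cO,E^\times)$.
\item The torus $Y(\cO,0)$ is rational of dimension at most $\varphi(e)$.
\item If $c=0$, then $\cO^\times\rightarrow(\cO/\varpi)^\times$ is surjective.
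\end{enumerate}
\end{lem}

\begin{proof}
Put $H:=\Ker\chi$, take $\sigma\in G$ with $\chi(\sigma)=\zeta_p$, and put $H':=\langle H,\sigma\rangle$. Multiplication by $1-\sigma$ on $\Z[G/H]$ factors through $\cO$ and gives an exact sequence
\begin{equation*}
0\rightarrow\cO\rightarrow\Z[G/H]\rightarrow\Z[G/H']\rightarrow 0.
\end{equation*}

(i): The composite $\cO\rightarrow\Z[G/H]\xrightarrow{\chi}\cO$ is $\varpi$, so Lemma \ref{lem:h90} (i) applies.

(ii): By the exact sequence, the torus is the Weil restriction from $L^{H'}$ of an open subset of $\mathbb{P}^{p-1}$.

(iii): Let $\zeta$ generate $\chi(G)$. If $\zeta$ has order $p$, then $\cO/\varpi=\F_p$, and the unit $(1-\zeta^a)/(1-\zeta)$ maps to $a\in\F_p^\times$. If $\zeta$ has order $4$, then the units of $\cO/\varpi=\F_2[C_2]$ are $1$ and $\zeta$. If $\zeta$ has order $8$, then the units of $\cO/\varpi=\F_2[C_4]$ are the $\zeta^i$ and the $\zeta^i(1+\zeta+\zeta^2)$. If $\zeta$ has order $9$, then $\cO/\varpi=\F_3[y]/(y^3)$ with $y=\zeta-1$, and its unit group is generated by $-1$, $\zeta=1+y$ and $-(1+\zeta)=1-y$. All the elements listed are units of $\cO$.
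\end{proof}

\begin{prop}\label{prop:form}
Let $(\cM,\xi)$ be a local pair, and let $M$ and $M'$ be principal forms of $\cM$. Then $Y(M,\xi)\approx Y(M',\xi)$.
\end{prop}

\begin{proof}
There is an integer $a$ prime to $p$ such that $aM\subset M'$, and $aM$ is a principal form. So we may assume $M\subset M'$. The finite module $M'/M$ has order prime to $p$, and hence is the direct sum of its $\chi$-components. If we add these components to $M$ one at a time, all intermediate lattices are principal. Therefore we may assume that $M'/M$ has only one component, say that of $\chi$.

The maps $M\rightarrow M_\chi$ and $M'\rightarrow M'_\chi$ now have the same kernel $M_0$. Let $U_0\subset U\subset U'$ be the unit modules defined by $\xi$ on $M_0\subset M\subset M'$, and put $E:=L(U_0)$. Identify both $M_\chi$ and $M'_\chi$ with $\cO^n$, where $\cO:=\cO_\chi$. The two torsors are determined birationally by classes $\eta,\eta'\in\Ext^1_G(\cO^n,E^\times)$. We have $\eta=\iota^*\eta'$, where $\iota$ is the matrix of the inclusion $M_\chi\subset M'_\chi$. If $\chi$ is trivial, then $\eta=\eta'=0$ and we are done. Otherwise, $\iota$ is invertible over the local ring $\cO/\varpi$. Recall that the special linear groups of a local ring are generated by elementary matrices.

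\textbf{Case 1.~$c=0$.} By Lemma \ref{lem:cycl} (iii), there is $\theta\in\mathrm{GL}_n(\cO)$ with $\theta\equiv\iota\bmod\varpi$. Lemma \ref{lem:cycl} (i) gives $\eta=\theta^*\eta'$. Hence $Y_U$ and $Y_{U'}$ are birational.

\textbf{Case 2.~$c=\varphi(e)$.} Take $u\in\cO$ with $u\det\iota\equiv 1\bmod\varpi$. There is $\theta\in\mathrm{SL}_{n+1}(\cO)$ with $\theta\equiv\iota\oplus u\bmod\varpi$, and then $(\eta,0)=\theta^*(\eta',0)$. Hence $Y_U\times Y(\cO,0)$ and $Y_{U'}\times Y(\cO,0)$ are birational. We conclude by Lemma \ref{lem:cycl} (ii).
\end{proof}

We write $Y(\cM,\xi)$ for $Y(M,\xi)$, where $M$ is any principal form of $\cM$. It is well defined up to $\approx$. The restriction of $\xi$ to a sublattice is again denoted by $\xi$.

\subsection{Exchange of orbits}

For $i\in\{1,2\}$, let $H_i$ be a subgroup of $G$, and let $x_i$ be the trivial coset in $X_i:=G/H_i$. We assume $\#X_1\geq\#X_2$. The following proposition may be viewed as the no-name lemma for two vector bundles on a gerbe. We give a direct proof.

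\begin{prop}\label{prop:exch}
Let $W$ be a unit module, and let $\nu_i\colon W\rightarrow\Z[X_i]$ be $G$-homomorphisms that vanish on $L^\times$. Assume that some $w\in W$ satisfies $\nu_1(w)=x_1$ and $\nu_2(w)=-x_2$. Then $Y_{\Ker\nu_2}$ is birational to $Y_{\Ker\nu_1}\times\A^{\#X_1-\#X_2}$.
\end{prop}

\begin{proof}
\textbf{Step 1.~Homogeneous coordinates.}
Put $X:=X_1\sqcup X_2$. Let $U_0$ and $R$ be the kernel and the image of $(\nu_1,\nu_2)\colon W\rightarrow\Z[X]$, and put $E:=L(U_0)$ and $B:=\Z[X]/R$. Choose a splitting $W=U_0\times R$ of abelian groups. It identifies $L(W)$ with the subfield of $E(t_x\mid x\in X)$ generated over $E$ by the monomials $t^r$ with $r\in R$. The group $G$ acts on this subfield, and $g(t^r)\in E^\times t^{gr}$.

Grade the polynomial ring by $B$, the degree of $t_x$ being the class of $x$. For a family $\mathbf{s}$ of homogeneous elements that are algebraically independent over $E$, let $E(\mathbf{s})_0$ be the field of quotients of homogeneous elements of $E[\mathbf{s}]$ of equal degree. It is generated over $E$ by the Laurent monomials in $\mathbf{s}$ of degree $0$. In particular,
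\begin{equation*}
L(\Ker\nu_2)=E(t_x\mid x\in X_1)_0,\qquad L(\Ker\nu_1)=E(t_y\mid y\in X_2)_0.
\end{equation*}

\textbf{Step 2.~A crossed product.}
By the assumption on $w$, the elements $x_1$ and $x_2$ have the same class $b\in B$. Let $D$ be the stabilizer of $b$; it contains $H_1$ and $H_2$. For $b'\in Gb$, let $V_i(b')$ be the $E$-span of the $t_x$ of degree $b'$ with $x\in X_i$, and put $V(b'):=V_1(b')\oplus V_2(b')$. Then $\dim_EV_i(b)=(D:H_i)$.

For $g\in G$ and $x\in X$ of class $b$, define $\gamma_g(x)\in E^\times$ by $g(t_x/t_{x_1})=\gamma_g(x)t_{gx}/t_{gx_1}$. Let $\widetilde{g}\colon V(b)\rightarrow V(gb)$ be the $g$-semilinear bijection that sends $t_x$ to $\gamma_g(x)t_{gx}$. It maps $V_i(b)$ onto $V_i(gb)$, and
\begin{equation}\label{eq:ratio}
g(v/v')=\widetilde{g}(v)/\widetilde{g}(v')\qquad\text{for all non-zero }v,v'\in V(b).
\end{equation}
For $g,h\in D$, it follows that $\widetilde{g}\,\widetilde{h}=\lambda(g,h)\widetilde{gh}$ with $\lambda(g,h)\in E^\times$, and $\lambda$ is a $2$-cocycle by associativity. Thus $V_1(b)$ and $V_2(b)$ are modules over the crossed product of $E$ and $D$ defined by $\lambda$. This is a central simple algebra over $E^D$, so its modules are determined by their dimensions. Since $G$ is a $p$-group, $q:=\#X_1/\#X_2$ is an integer. Hence there is an isomorphism of modules
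\begin{equation*}
(\phi_1,\ldots,\phi_q)\colon V_2(b)^{\oplus q}\xrightarrow{\cong}V_1(b).
\end{equation*}

\textbf{Step 3.~New variables.}
Put $f_j:=\phi_j(t_{x_2})/t_{x_2}\in L(W)$. By \eqref{eq:ratio}, we have $gf_j=\phi_j(t_{gx_2})/t_{gx_2}$ for $g\in D$. In particular, $H_2$ fixes $f_j$. So for $g\in G$ and $y=gx_2$ we may define
\begin{equation*}
f_{j,y}:=gf_j,\qquad \ell_{j,y}:=f_{j,y}t_y.
\end{equation*}
If $y$ has class $b$, then $\ell_{j,y}=\phi_j(t_y)$, and these elements form a basis of $V_1(b)$. For such $y$ and any $g\in G$, equation \eqref{eq:ratio} gives $\ell_{j,gy}=\gamma_g(y)^{-1}\widetilde{g}(\ell_{j,y})$. Hence the $\ell_{j,gy}$ form a basis of $V_1(gb)$. Therefore all the $\ell_{j,y}$ together form a basis of $\bigoplus_{x\in X_1}Et_x$, and $\ell_{j,y}$ is homogeneous of the same degree as $t_y$. With $E':=E(\ell_{1,y}\mid y\in X_2)_0$, we obtain
\begin{equation*}
L(\Ker\nu_2)=E'(f_{j,y}/f_{1,y}\mid 2\leq j\leq q,\ y\in X_2).
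\end{equation*}
The $\#X_1-\#X_2$ elements $f_{j,y}/f_{1,y}=\ell_{j,y}/\ell_{1,y}$ are algebraically independent over $E'$ and are permuted by $G$.

The substitution $t_y\mapsto\ell_{1,y}$ is an $E$-isomorphism $L(\Ker\nu_1)\rightarrow E'$. It sends $t^r$ to $t^r\prod_yf_{1,y}^{r_y}$. Since $gf_{1,y}=f_{1,gy}$, it commutes with $G$. Lemma \ref{lem:h90} (ii) now gives the assertion.
\end{proof}

After localization at $p$, the assumption on $w$ is no longer needed.

\begin{cor}\label{cor:exch}
Let $(\cN,\xi)$ be a local pair, and let $\nu_i\colon\cN\rightarrow\Zp[X_i]$ be surjective $\Lambda$-homomorphisms, possibly equal. Then
\begin{enumerate}
\item $Y(\cN,\xi)\approx Y(\Ker\nu_1,\xi)\times\A^{\#X_1}$;
\item $Y(\Ker\nu_2,\xi)\approx Y(\Ker\nu_1,\xi)\times\A^{\#X_1-\#X_2}$.
\end{enumerate}
\end{cor}

\begin{proof}
A group is not the union of two proper subgroups. So there is $v\in\cN$ such that $\nu_i(v)=u_ix_i$ with $u_i\in\Lambda\setminus\fm=\Lambda^\times$ for both $i$. As $\Lambda$ is commutative, we may replace $\nu_1$ and $\nu_2$ by $u_1^{-1}\nu_1$ and $-u_2^{-1}\nu_2$. Then $\nu_1(v)=x_1$ and $\nu_2(v)=-x_2$, and the kernels are unchanged.

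Choose a $G$-stable complement of $\Q[G]v$ in $\cN\otimes\Q$, and a full $\Z[1/p]$-lattice $C$ in it that is a direct sum of modules of the form $\cO_\chi[1/p]$. After multiplying $C$ by a positive integer, we have $\nu_i(C)\subset\Z[1/p][X_i]$. Put
\begin{equation*}
N:=\cN\cap(\Z[1/p][G]v\oplus C).
\end{equation*}
This is a principal form of $\cN$ containing $v$, and $\nu_i(N)=\Z[X_i]$. By Lemma \ref{lem:prin}, $N\cap\Ker\nu_i$ is a principal form of $\Ker\nu_i$. Now apply Lemma \ref{lem:h90} and Proposition \ref{prop:exch} to the unit module defined by $(N,\xi)$.
\end{proof}

\section{Proof of Theorem \ref{mth1}}\label{sect:pf1}

\begin{thm}\label{thm:link}
Let $(\cM,\xi)$ and $(\cM',\xi')$ be linked local pairs with $\rk\cM=\rk\cM'$. Then $Y(\cM,\xi)\approx Y(\cM',\xi')$.
\end{thm}

\begin{proof}
Let $(\cN,\widetilde{\xi})$ be a local pair that links them. Write
\begin{equation*}
\cN/\cM=\bigoplus_{i\in\cI}\Zp[X_i],\qquad \cN/\cM'=\bigoplus_{i\in\cI'}\Zp[X_i],
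\end{equation*}
where the $X_i$ are transitive $G$-sets and $\cI\cap\cI'=\emptyset$. Put $a_i:=\#X_i$. Let $\nu_i\colon\cN\rightarrow\Zp[X_i]$ be the projection, and let $\overline{\nu}_i\in\Hom(\cN,\F_p)$ be its reduction modulo $\fm$.

Call $\cJ\subset\cI\cup\cI'$ \emph{independent} if $(\overline{\nu}_i)_{i\in\cJ}$ is linearly independent, and a \emph{basis} if it is maximal with this property. By Nakayama's lemma, $\cJ$ is independent if and only if $\cN\rightarrow\bigoplus_{i\in\cJ}\Zp[X_i]$ is surjective. In this case let $\cM_\cJ$ be the kernel, and put $Y_\cJ:=Y(\cM_\cJ,\widetilde{\xi})$ and $a(\cJ):=\sum_{i\in\cJ}a_i$. If $i\notin\cJ$ and $\cJ\cup\{i\}$ is independent, then $\nu_i$ is surjective on $\cM_\cJ$.

Fix an independent set $\cJ^*$ for which $a(\cJ^*)$ is maximal; it is a basis. We claim that
\begin{equation}\label{eq:desc}
Y_\cJ\approx Y_{\cJ^*}\times\A^{a(\cJ^*)-a(\cJ)}
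\end{equation}
for every independent $\cJ$. By Corollary \ref{cor:exch} (i), we may enlarge $\cJ$ and assume that it is a basis. We use induction on $\#(\cJ\setminus\cJ^*)$. Take $i\in\cJ\setminus\cJ^*$. By the symmetric exchange property of bases of a vector space, there is $j\in\cJ^*\setminus\cJ$ such that both
\begin{equation*}
\cJ_1:=(\cJ\setminus\{i\})\cup\{j\}\quad\text{and}\quad(\cJ^*\setminus\{j\})\cup\{i\}
\end{equation*}
are bases. The maximality of $a(\cJ^*)$ forces $a_j\geq a_i$. Corollary \ref{cor:exch} (ii), applied to $\nu_j$ and $\nu_i$ on $\cM_{\cJ\setminus\{i\}}$, gives $Y_\cJ\approx Y_{\cJ_1}\times\A^{a_j-a_i}$. The induction hypothesis for $\cJ_1$ now proves \eqref{eq:desc}.

The sets $\cI$ and $\cI'$ are independent, and $a(\cI)=a(\cI')$. Hence \eqref{eq:desc} gives $Y_\cI\approx Y_{\cI'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mth1}]
The implication (i) $\Rightarrow$ (ii) is clear. Assume (ii). By Lemma \ref{lem:swan}, the local pairs defined by $Y$ and $Y'$ are linked. The two character groups are principal, so Theorem \ref{thm:link} gives $Y\approx Y'$. By the definition of $c$, this proves both (1) and (2).
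\end{proof}

\begin{proof}[Proof of Corollary \ref{mth4}]
Let $\bK$ be an \'etale subalgebra of a central simple algebra $A$ with $\dim\bK=\deg A$. The torus $(\Res_{\bK/k}\G_m)/\G_m$ acts on $\SB(A)$ with a dense open orbit, which is a torsor. If $L$ splits $\bK$, this torus is principal by Lemma \ref{lem:prin}. Two products of Severi--Brauer varieties are stably birational if and only if their factors generate the same subgroup of $\mathrm{Br}(k)$ (\cite[Proposition 14]{Kol05}). Hence the assertion follows from Theorem \ref{mth1} (1).
\end{proof}

\section{Proof of Theorem \ref{mth2}}\label{sect:pf2}

\begin{dfn}
For a $\Lambda$-lattice $F$, let $\delta(F)$ be the least rank of the kernel of a surjection from a permutation $\Lambda$-lattice onto $F$. For a torus $T$ split by $L$, put $\delta(T):=\delta(F(T))$.
\end{dfn}

The number $\delta(F)$ is computed by a greedy choice of basis, as in \cite{KM08} and \cite{LMMR}. Put $\overline{F}:=F/\fm F$. For $j\geq 0$, let $\overline{F}_j\subset\overline{F}$ be the span of the images of the $F^H$ with $(G:H)\leq p^j$, and put $\overline{F}_{-1}:=0$.

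\begin{lem}\label{lem:addi}
We have
\begin{equation*}
\delta(F)=\sum_{j\geq 0}p^j\dim_{\F_p}(\overline{F}_j/\overline{F}_{j-1})-\rk F.
\end{equation*}
In particular, $\delta$ is additive on direct sums, and it is unchanged by adding permutation summands.
\end{lem}

\begin{proof}
A surjection $\bigoplus_i\Zp[G/H_i]\rightarrow F$ is the same as a family of elements $f_i\in F^{H_i}$ whose images span $\overline{F}$. For each $j$, at least $\dim(\overline{F}/\overline{F}_{j-1})$ of the indices $i$ satisfy $(G:H_i)\geq p^j$. Extending a basis from $\overline{F}_{j-1}$ to $\overline{F}_j$ step by step gives equality for all $j$ at once.
\end{proof}

By \eqref{eq:flab} and Lemma \ref{lem:addi}, we have $\delta(T)\leq\dim T$. More generally:

\begin{prop}\label{prop:lowb}
Let $T$ be a torus split by $L$, and $V$ a $k$-variety stably birational to $T$. Then $\dim V\geq\delta(T)$.
\end{prop}

\begin{proof}
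A flabby resolution of $X^*(T)$ gives an exact sequence $1\rightarrow S\rightarrow R\rightarrow T\rightarrow 1$ of tori split by $L$, where $R$ is quasi-trivial and $X^*(S)$ is flabby. We use two known results.
\begin{itemize}
\item[(a)] The essential dimension of a torus $S$ split by the $p$-extension $L/k$ is given by $\ed(S)=\delta(X^*(S)\otimes\Zp)$ (\cite[Theorem 1.1 and Corollary 5.1]{LMMR}).
\item[(b)] If $X^*(S)$ is flabby, then $H^1(K,S)\rightarrow H^1(K(s_1,\ldots,s_n),S)$ is bijective for every field $K\supset k$ (\cite[\S2]{CS87}).
\end{itemize}
Suppose that $T\times\A^m$ is birational to $V\times\A^n$. The variety $R\times\A^m$ is open in a linear representation of $S$. Hence the generic fiber of $R\times\A^m\rightarrow T\times\A^m$ is a versal $S$-torsor, and its essential dimension is $\ed(S)$. This equals $\delta(T)$ by (a). On the other hand, the torsor descends to $k(V)$ by (b).
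\end{proof}

\begin{proof}[Proof of Theorem \ref{mth2}]
For $F$ as in the statement, choose a surjection from a permutation $\Lambda$-lattice onto $F$ whose kernel has rank $\delta(F)$. Let $T_F$ be the torus whose character group is a principal form of this kernel. Then $F(T_F)\cong F$ and $\dim T_F=\delta(F)$.

(i): Write $F(T)=F_1\oplus\cdots\oplus F_n$ with indecomposable $F_i$. Put $m:=\dim T-\delta(T)$ and $T':=\G_m^m\times\prod_iT_{F_i}$. Then $F(T')\cong F(T)$, and $\dim T'=\dim T$ by Lemma \ref{lem:addi}. Let $\cM$ and $\cM'$ be the localized character groups. After adding permutation summands, they have flabby resolutions with the same cokernel:
\begin{equation*}
0\rightarrow\cM\rightarrow P\rightarrow F\rightarrow 0,\qquad 0\rightarrow\cM'\rightarrow P'\rightarrow F\rightarrow 0.
\end{equation*}
The pair $(P\times_FP',0)$ links $(\cM,0)$ and $(\cM',0)$. Hence $T$ and $T'$ are birational by Theorem \ref{thm:link}. The uniqueness follows from the invariance of $F(T)$ and the Krull--Schmidt theorem.

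(ii): The torus $\prod_iT_{F_i}$ has dimension $\delta(T)$, and Proposition \ref{prop:lowb} excludes smaller varieties.
\end{proof}

The following example will be used in the next section.

\begin{prop}\label{prop:norm}
If $G$ is not cyclic, then $\delta(T_{L/k})=\#G-1$. Thus the norm one torus $T_{L/k}$ is not stably birational to any variety of smaller dimension.
\end{prop}

\begin{proof}
Let $g_1,\ldots,g_n$ generate $G$, and let $I\subset\Z[G]$ be the augmentation ideal. The kernel $R$ of the surjection $\Z[G]^n\rightarrow I$ given by the $g_i^{-1}-1$ satisfies $H^1(H,R)\cong\widehat{H}^{-1}(H,\Z)=0$ for all subgroups $H$. Dualizing and localizing, we obtain a flabby resolution of $I^\circ\otimes\Zp$ with cokernel
\begin{equation*}
F=\Lambda^n/\Lambda\cdot(g_1-1,\ldots,g_n-1).
\end{equation*}
Here $\dim\overline{F}=n$ and $\rk F=n\#G-(\#G-1)$. By Lemma \ref{lem:addi}, it suffices to prove $F^{\langle\sigma\rangle}\subset\fm F$ for every $\sigma\in G$ of order $p$.

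Let $(a_1,\ldots,a_n)$ represent an element fixed by $\sigma$. There is $b\in\Lambda$ such that $(\sigma-1)a_i=b(g_i-1)$ for all $i$. Then the image of $b$ in $\Zp[G/\langle\sigma\rangle]$ is $G$-invariant, so $\varepsilon(b)$ is divisible by $\#G/p$. Since $G$ is not cyclic, $\varepsilon(b)$ kills $G$. Reading the equation in $(I/I^2)\otimes\Zp\cong G$, we get $\sigma^{\varepsilon(a_i)}=1$. Hence $a_i\in\fm$ for all $i$.
\end{proof}

\section{Proof of Theorem \ref{mth3}}\label{sect:pf3}

In this section, $p$ is odd and $G$ is elementary abelian. A \emph{hyperplane} of a group is a subgroup of index $p$. For a product $\bK=\prod_iK_i$ of intermediate fields of $L/k$, we use the following notation:
\begin{itemize}
\item $H_i:=\Gal(L/K_i)$, $\cH$ is the set of the $H_i$, and $\cL$ is the set of hyperplanes of $G$ in $\cH$;
\item $\omega(H):=1$ if the subgroup $H$ is contained in some $H_i$, and $\omega(H):=0$ otherwise;
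\item $s(H)$ is the number of members of $\cL$ that contain $H$;
\item $I_\bK:=\Ker(\bigoplus_i\Z[G/H_i]\rightarrow\Z)$ is the cocharacter group of $T_{\bK/k}$.
\end{itemize}
The corresponding objects for $\bK'$ carry a prime.

\subsection{First step: Groups of order $p^2$}

Suppose $\#G=p^2$. If $\bK\neq k$ is reduced, then either $\bK=L$ or $\bK$ is a product of distinct fields of degree $p$.

\begin{lem}\label{lem:rank2}
Assume $\#G=p^2$, and let $\bK,\bK'\neq k$ be reduced. If $T_{\bK/k}$ and $T_{\bK'/k}$ are stably birational, then $\#\cL=\#\cL'$.
\end{lem}

\begin{proof}
Put $n:=\#\cL$ and $J:=I_\bK^\circ$. Let $\Sha^2_\omega(G,J)$ be the group of classes in $H^2(G,J)$ that vanish on all cyclic subgroups. It is a stable birational invariant (\cite[Proposition 9.5]{CS87}). Its value is known (cf.~\cite{BP20}), and we recall the computation. For $n=0$, it is $H^3(G,\Z)\cong\Z/p\Z$. For $n\geq 2$, put $P:=\bigoplus_i\Z[G/H_i]$ and consider
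\begin{equation*}
H^2(G,\Z)\rightarrow H^2(G,P)\rightarrow H^2(G,J)\rightarrow H^3(G,\Z).
\end{equation*}
The first map is restriction of characters to the $H_i$, so its cokernel has order $p^{n-2}$. The last map factors through $H^2(G,I_{K_1}^\circ)$, and $\Sha^2_\omega(G,I_{K_1}^\circ)=0$. Hence $\Sha^2_\omega(G,J)$ is contained in this cokernel. Conversely, if $C$ has order $p$, then $H^2(C,P)$ is zero or $H^2(C,\Z)\otimes\Z[G/C]$. Its $G$-invariant elements come from $H^2(C,\Z)$, and so they vanish in $H^2(C,J)$. Therefore $\#\Sha^2_\omega(G,J)=p^{n-2}$.

By Theorem \ref{thm:hko}, the torus is stably rational exactly when $n=1$. So it remains to separate $n=0$ from $n=3$. If $n=3$, the torus contains $\G_m^2$ and is stably birational to the quotient, which has dimension $3p-3<p^2-1$. Proposition \ref{prop:norm} shows that this is impossible for $n=0$.
\end{proof}

\subsection{Second step: Quotients of order $p^2$}

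The computation below is an instance of the reductions in \cite[\S3]{HKO}.

\begin{lem}\label{lem:quot}
Let $\bK,\bK'\neq k$ be reduced, and $H$ a subgroup of index $p^2$. Assume
\begin{itemize}
\item $T_{\bK/k}$ and $T_{\bK'/k}$ are stably birational;
\item $\omega(H)=\omega'(H)=1$;
\item $s(H)>0$ or $\cL=\emptyset$; and
\item $s'(H)>0$ or $\cL'=\emptyset$.
\end{itemize}
Then $s(H)=s'(H)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:swan}, there is a $G$-lattice that surjects onto $I_\bK$ and onto $I_{\bK'}$ with permutation kernels. If $P$ is permutation, then $H^1(H,P)=0$ and $P^H$ is permutation. So the same property holds for $I_\bK^H$ and $I_{\bK'}^H$. By Lemma \ref{lem:h90}, the tori with these cocharacter groups are stably birational.

Let $\bK_0$ be the product of the $K_i$ with $H\subset H_i$. It is split by $L^H$ and has exactly $s(H)$ factors of degree $p$. By Lemma \ref{lem:rank2}, it suffices to prove that $I_\bK^H$ is the direct sum of $I_{\bK_0}$ and a permutation lattice. We have
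\begin{equation*}
I_\bK^H=\Ker\Bigl(\bigoplus_i\Z[G/HH_i]\xrightarrow{(w_i\varepsilon)_i}\Z\Bigr),\qquad w_i:=(H:H\cap H_i).
\end{equation*}
Let $\pi\colon P_0\rightarrow\Z$ be the part of this map where $w_i=1$, so that $\Ker\pi=I_{\bK_0}$. It is enough to show that each remaining $w_i\varepsilon$ factors through $\pi$, that is, $w_i\in\pi(P_0^{H_i})$.

If $s(H)>0$, then $p\in\pi(P_0^G)$, and $p$ divides $w_i$. If $\cL=\emptyset$, then $P_0=\Z[G/H]$ and $\pi(P_0^{H_i})=(H_i:H\cap H_i)\Z$. This contains $w_i$, because $\#H_i\leq\#H$.
\end{proof}

\subsection{Final step: General case}

Call an integer-valued function on the subgroups of $G$ \emph{linear} if it is an integral combination of the constant function and the indicator functions of the conditions $H\subset Q$, where $Q$ runs through the hyperplanes of $G$. Such functions are familiar from Borel's formula for group actions on spheres; see \cite{BY07}. The restriction of a linear function to the subgroups of a subgroup is linear. If $h$ is linear and $h(G)=0$, then
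\begin{equation}\label{eq:line}
h(H)=\sum_{Q\supset H,\ (G:Q)=p}h(Q).
\end{equation}

\begin{prop}\label{prop:line}
If $T_{\bK/k}$ and $T_{\bK'/k}$ are stably birational, then $\omega-\omega'$ is linear. If moreover $\omega(G)=\omega'(G)=0$, then $\omega-s=\omega'-s'$.
\end{prop}

\begin{proof}
We argue by induction on $\#G$, and may assume that $\bK$ and $\bK'$ are reduced. If one of them is $k$, then both tori are stably rational, and $\omega$ and $\omega'$ are linear by Theorem \ref{thm:hko}. So assume $\bK,\bK'\neq k$, and put
\begin{equation*}
d:=(\omega-s)-(\omega'-s').
\end{equation*}
The functions $s$ and $s'$ are linear, so it suffices to prove $d=0$. By definition, $d$ vanishes at $G$ and at all hyperplanes. In particular, we may assume $\#G\geq p^2$.

Let $Q$ be a hyperplane. Over $L^Q$, the two tori are multinorm one tori whose functions are the restrictions of $\omega$ and $\omega'$. By the induction hypothesis, $d$ is linear on the subgroups of $Q$. By \eqref{eq:line} for $Q$, it therefore suffices to show that $d$ vanishes at all subgroups of index $p^2$ in $G$.

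We first show that $d$ is constant on these subgroups. Let $H_0$ have index $p^3$. The subgroups of index $p^2$ and $p$ that contain $H_0$ are the points and the lines of a projective plane. By \eqref{eq:line}, the sum of $d$ along every line is $d(H_0)$. Adding over the lines through a point $H$, we get
\begin{equation*}
(p+1)d(H_0)=p\,d(H)+\sum_{H'}d(H'),
\end{equation*}
where $H'$ runs through all points. Thus $d$ is constant on the plane. Any two subgroups of index $p^2$ are joined by a chain in which consecutive members lie in such a plane. So $d$ takes a single value $\kappa$ on them. By symmetry, we may assume $\kappa\leq 0$.

\textbf{Case 1.~$\cL=\cL'=\emptyset$.} If $\#G=p^2$, then $\kappa=d(\{1\})=0$. Otherwise $d(H_0)=(p+1)\kappa$ for any $H_0$ of index $p^3$. Since $|d|=|\omega-\omega'|\leq 1$, we obtain $\kappa=0$.

\textbf{Case 2.~$\cL\cup\cL'\neq\emptyset$.} Take $Q\in\cL'$ if possible, and $Q\in\cL$ otherwise. Over $L^Q$, one of the two tori is rational, so both are stably rational. Theorem \ref{thm:hko} then gives a hyperplane $H$ of $Q$ with $\omega(H)=\omega'(H)=1$. We have $s(H)=s'(H)-\kappa\geq s'(H)$. By the choice of $Q$, it follows that $s(H)>0$, and that $s'(H)>0$ unless $\cL'=\emptyset$. Hence Lemma \ref{lem:quot} applies and gives $\kappa=0$.
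\end{proof}

\begin{proof}[Proof of Theorem \ref{mth3}]
(i) $\Rightarrow$ (ii) is clear.

(iii) $\Rightarrow$ (i): It suffices to treat one move, say from $K_1$ to $K_1'$. We may assume $K_1'\subset L$. Let $\psi,\psi'\colon G\rightarrow\Z/p\Z$ be characters that define $K_1$ and $K_1'$. For $j\geq 2$, their restrictions to $H_j$ have the same kernel. So there is an integer $b_j$ prime to $p$ such that $\psi-b_j\psi'$ vanishes on $H_j$.

Let $k'$ be the function field of $\prod_{j\geq 2}\Res_{K_j/k}\G_m$, let $(z_j)_j$ be the generic point, and put $n_j:=\N_{K_j/k}(z_j)$. The symbol $(\psi-b_j\psi',n_j)\in\mathrm{Br}(k')$ vanishes by the projection formula. Hence the cyclic algebras
\begin{equation*}
\Bigl(\psi,\prod_{j\geq 2}n_j^{-1}\Bigr)\quad\text{and}\quad\Bigl(\psi',\prod_{j\geq 2}n_j^{-b_j}\Bigr)
\end{equation*}
are isomorphic. The norm hypersurface $\N_{K_1/k}(z)=f$ is birational to the Severi--Brauer variety of $(\psi,f)$ (\cite{Ami55}), and similarly for $\psi'$. Therefore $T_{\bK/k}$ is birational to the torus
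\begin{equation*}
T''\colon\quad\N_{K_1'/k}(z)\prod_{j\geq 2}\N_{K_j/k}(z_j)^{b_j}=1.
\end{equation*}
The map $(z,(z_j)_j)\mapsto(z,(z_j^{b_j})_j)$ is an isogeny $T''\rightarrow T_{\bK'/k}$ of degree prime to $p$. Both tori are principal by Lemma \ref{lem:prin}, so they are birational by Proposition \ref{prop:form}.

(ii) $\Rightarrow$ (iii): Proposition \ref{prop:line} gives $\omega-s=\omega'-s'$. Evaluating at the trivial subgroup, we get $\#\cL=\#\cL'$. If $\cL=\cL'$, then $\omega=\omega'$, and hence $\cH=\cH'$. Otherwise, take $Q\in\cL\setminus\cL'$ and $Q'\in\cL'\setminus\cL$, and put $H:=Q\cap Q'$.

Over $L^{Q'}$, the torus $T_{\bK'/k}$ is rational, so $T_{\bK/k}$ is stably rational. By Theorem \ref{thm:hko}, one of the groups $H_j\cap Q'$ contains all the others. It contains $H$ and is a proper subgroup of $Q'$, so it equals $H$. Thus $H_j\cap Q'\subset H$ for all $j$. In the same way, $H_j'\cap Q\subset H$ for all $j$.

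Let $H_j\in\cH\setminus\{Q\}$. If $H_j$ is a hyperplane, then $H_j\cap Q'=H$, and hence $H_j\cap Q=H$. If it is not, then $\omega(H_j)-s(H_j)=1$ because $\bK$ is reduced. So $\omega'(H_j)=1$, which gives $H_j\cap Q\subset H$. In both cases,
\begin{equation*}
H_j\cap Q=H_j\cap H=H_j\cap Q'.
\end{equation*}
Therefore replacing $L^Q$ by $L^{Q'}$ is a move as in (iii). The new algebra is reduced, since $H_j\cap Q'\neq H_j$. Its torus is birational to $T_{\bK/k}$ by the previous part, and $\#(\cL\setminus\cL')$ has decreased. Induction on this number completes the proof.
\end{proof}

\end{document}
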